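\documentclass[onecolumn, 11pt, letterpaper]{article}

\usepackage[linesnumbered,ruled]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin = 1in]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\polylog}{polylog}

\title{Envy-Free Cake Cutting: Protocols with Nearly Quadratic Query Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An envy-free division of a cake among $n$ agents is now known to be computable with polynomially many Robertson--Webb queries. The known protocols, however, remain far above the $\Omega(n^2)$ lower bound.

We close this gap, up to polylogarithmic factors, in two settings. For arbitrary valuations, we give a deterministic protocol that allocates the whole cake with envy at most $\varepsilon$ using $O(n^2\polylog n\cdot\log(1/\varepsilon))$ queries. For piecewise polynomial densities of bounded degree with at most $k$ pieces each, we give a zero-error randomized protocol that finds a complete and \emph{exactly} envy-free allocation using $O(n^2\polylog n\cdot\log(nk))$ expected queries, without knowing $k$. A quadratic lower bound holds already for $\varepsilon=1/n$ and $k=5$. Thus the first protocol is nearly optimal whenever $1/\varepsilon$ lies between $n$ and a quasipolynomial in $n$, and the second whenever $k\ge5$ is at most quasipolynomial.
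\end{abstract}

\newpage

\section{Introduction}

In the cake cutting problem, $n$ agents share a divisible resource whose parts they value differently. A protocol learns their preferences by asking them to evaluate intervals and to mark cuts~\cite{RW}. The outcome is \emph{envy-free} if nobody prefers another agent's share to her own. The main algorithmic question of the area is how many queries this takes.

Procaccia~\cite{Pro} proved that $\Omega(n^2)$ queries are necessary. The first bounded protocol, due to Aziz and Mackenzie~\cite{AM}, needed a tower of exponentials. This cost prompted a search for cheaper notions of fairness, including notions in which agents look only at their neighbors in a graph~\cite{AKP,BQZ}. In that line, Bei et al.~\cite{Bei} obtained local proportionality on every undirected graph with $O(14^n)$ queries. They asked for polynomial bounds, for directed graphs, and for local envy-freeness.

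In 2026, envy-freeness itself was shown to have polynomial query complexity~\cite{MS,FH,Aziz}, which yields polynomial bounds for all of these relaxations. The best bounds we are aware of are $O(n^6\log n)$ for deterministic protocols and $\widetilde O(n^5)$ in expectation (see~\cite{Aziz}). What remains is to find the right exponent. This was open even when a small envy $\varepsilon$ is tolerated. There, $O(n/\varepsilon)$ queries suffice~\cite{BN}, but the known methods whose cost grows only with $\log(1/\varepsilon)$ are at least cubic in $n$.

\paragraph{Our Contribution.}
We show that the exponent is $2$ in two general settings.
\begin{itemize}
\item For arbitrary valuations, a deterministic protocol finds a complete allocation with envy at most $\varepsilon$ using $O(n^2\polylog n\cdot\log(1/\varepsilon))$ queries (Theorem~\ref{thm:main}).
\item For piecewise polynomial densities of bounded degree with at most $k$ pieces each, a zero-error randomized protocol finds a complete, exactly envy-free allocation using $O(n^2\polylog n\cdot\log(nk))$ expected queries (Theorem~\ref{thm:exact}). Nothing is assumed about the positions of the breakpoints or the sizes of the coefficients.
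\end{itemize}
We also record a lower bound of $\Omega(n\min\{n,1/\varepsilon\})$, valid for randomized protocols and for step densities with five pieces (Theorem~\ref{thm:lower}). Together with~\cite{BN}, these results determine the query complexity of $\varepsilon$-envy-freeness as $\widetilde\Theta(n\min\{n,1/\varepsilon\})$ for all $2^{-\polylog n}\le\varepsilon\le1/10$. They determine the randomized complexity of exact envy-freeness as $\widetilde\Theta(n^2)$ for all $5\le k\le 2^{\polylog n}$. Since the guarantees are global, they imply the corresponding local guarantees on all graphs at once, directed or not.

We do not settle exact envy-freeness for arbitrary valuations. Our polylogarithmic factors are also large, and we count only queries, not computation.

The usual way to remove envy is to pay the agents with pieces that everybody values alike. Such a piece may need about $n$ intervals, so paying all agents takes about $n^2$ cuts, and having everyone evaluate those cuts takes $n^3$ queries. Our first protocol makes only $n\polylog n$ cuts per bit of precision. It does so by giving up on common values. Each agent is paid in her own \emph{coins}, and we require only that no coin is worth much more to an agent than her own coins are.

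Three ideas make this work. First, a convex program tells us where to cut, and it produces coins in a whole range of denominations with few cuts. Second, these rough coins can be made very precise if a small fraction of them may be discarded, because the freedom to discard keeps all corrections small. Third, precise coins can repair an existing allocation without discarding any of its bundles, even though the agents disagree about the exchange rates between denominations.

\paragraph{Related Work.}
Ye and Bai~\cite{YB} gave a single-exponential envy-free protocol, and Psomas~\cite{Pso} gave an elementary bounded one. Mackenzie and Suzuki~\cite{MS} obtained the first polynomial expected bound, which Farhadi and Hajiaghayi~\cite{FH} improved. Aziz~\cite{Aziz} obtained the first deterministic polynomial bound. Repairing a small envy from a reserve, possibly after permuting whole bundles, is a central step in~\cite{Pso,MS,FH,Aziz}. We take that step from these papers and implement an approximate version of it with nearly quadratically many queries.

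For approximate division, the splitting algorithm of Alon and Graur~\cite{AG} yields $n$ nearly equal shares with $O(n^2\log(n/\varepsilon))$ cuts. Aziz~\cite{Aziz} adapts it to Robertson--Webb queries inside his repair step, at a cost of $O(n^4\log(n/\varepsilon))$ queries. For structured valuations, Kurokawa, Lai and Procaccia~\cite{KLP} handle piecewise linear densities with $k$ breakpoints using $O(n^6k\log k)$ queries, and Br\^anzei~\cite{Bra} handles polynomial densities. Our use of intervals free of breakpoints follows~\cite{KLP}. On graphs, Tucker-Foltz~\cite{TF} proved a quadratic lower bound for local proportionality, and Ghalme et al.~\cite{GHMR} studied local envy-freeness on trees.

We borrow several classical tools. Our convex programs are variants of the Eisenberg--Gale program~\cite{EG} and of its use for cakes~\cite{Wel}. Removing envy by subsidies goes back to~\cite{ADG,HS}. Lemma~\ref{lem:prices} uses the layered counting familiar from matching algorithms~\cite{HK}. The repair step combines an ascending auction~\cite{DGS} with the idea of a minimal envied set~\cite{CKMS}. The lower bound adapts the perturbation argument of~\cite{FH} to positive $\varepsilon$.

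\paragraph{Structure.}
Section~\ref{sec:prelim} fixes the model and the basic concepts. Section~\ref{sec:protocol} presents and analyzes the approximate protocol. Section~\ref{sec:exact} derives the exact protocol from it, and Section~\ref{sec:lower} proves the lower bound. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}
\label{sec:prelim}

The cake is $[0,1]$, and a \emph{piece} is a finite union of intervals. Each agent $i\in\{1,\dots,n\}$ has a valuation $f_i$, which is a nonatomic measure with $f_i([0,1])=1$. We ignore single points. A protocol may ask two kinds of queries.
\begin{itemize}
\item An \emph{evaluation query} returns $f_i([x,y])$ for given $i,x,y$.
\item A \emph{cut query} returns some $y$ with $f_i([x,y])=\alpha$, for given $i,x$ and feasible $\alpha$.
\end{itemize}
Computation between queries is free. An \emph{allocation} is a list $A_1,\dots,A_n$ of disjoint pieces, called \emph{bundles}. It is a \emph{complete} allocation of a piece $R$ if its union is $R$.

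\begin{definition}[Envy]
The envy of agent $i$ is $\max_j f_i(A_j)-f_i(A_i)$. An allocation is $\varepsilon$-envy-free if every agent has envy at most $\varepsilon$, and envy-free if this holds with $\varepsilon=0$.
\end{definition}

If allocations of two disjoint pieces are merged, each agent's envy is at most the sum of her two envies.

\subsection{Central Concepts Used in Our Protocol}

A point $x$ is \emph{recorded} once we know $f_i([0,x])$ for every $i$. A piece is \emph{known} if all its endpoints are recorded, in which case we know its value to everybody. An agent can split a known piece into two parts that she values equally with at most one cut query, since we know which interval contains the halfway point. We record every new cut point at once. It therefore suffices to count \emph{cuts}, each of which costs $n+1$ queries.

\begin{definition}[Coins]
A coin system of size $Q$, accuracy $\Gamma$ and units $t_1,\dots,t_n>0$ consists of disjoint known pieces $C_{j,h}$, for $j\le n$ and $h\le Q$, such that for all $i,j,h$,
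\[
f_i(C_{i,h})\ge(1-\Gamma)t_i\qquad\text{and}\qquad f_i(C_{j,h})\le(1+\Gamma)t_i .
\]
The pieces $C_{i,h}$ are the coins of agent $i$.
\end{definition}

\begin{definition}[Holding]
A holding is a family of disjoint, possibly empty, known pieces called items. Each item is held by one agent, and all agents hold the same number of items. The top value of agent $i$ is her largest value for any item. Her spread is her top value minus her smallest value for an item she holds.
\end{definition}

If every agent holds $q$ items and receives their union, then her envy is at most $q$ times her spread.

\subsection{Two Standard Facts}

The first fact follows from Bernstein's inequality.

\begin{fact}\label{fact:tail}
Let $X$ be a sum of independent random variables with values in $[0,c]$, let $M\ge\mathbb E X$, and let $0<\gamma\le1$. Then $\Pr[\,|X-\mathbb EX|\ge\gamma M\,]\le2\exp(-\gamma^2M/(3c))$.
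\end{fact}

We apply it only to random choices among known pieces. If such a choice succeeds with positive probability, a deterministic protocol finds a successful outcome by exhaustive search, without any queries.

\begin{fact}[\cite{Str,Su}]\label{fact:connected}
For any $n$ nonnegative integrable densities on an interval, there is a complete envy-free allocation in which every bundle is a possibly empty interval.
\end{fact}

\section{The Approximately Envy-Free Protocol}
\label{sec:protocol}

The Main Protocol (Algorithm~\ref{alg:main}) keeps a partial allocation whose envy is tiny compared with the residue. Each round sets a part of the residue aside and uses the rest in two ways. The Repair Protocol (Subsection~\ref{sub:repair}) reduces the existing envy, and the Divide Protocol (Subsection~\ref{sub:divide}) hands out what is left. Both rely on the coins built in Subsections~\ref{sub:price} and~\ref{sub:mint}.

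\begin{algorithm}[ht]
\SetAlgoLined
\KwIn{A known piece $R$ that every agent values positively, and $0<\varepsilon\le1/2$.}
\KwOut{A complete allocation of $R$.}
Start with empty bundles $A_1,\dots,A_n$.

\For{$\lceil\log_4(2/\varepsilon)\rceil$ rounds}{
Set aside $R'\subseteq R$ with $f_i(R)/32\le f_i(R')\le f_i(R)/4$ for all $i$.

Run Repair on the bundles, with $R\setminus R'$ as its reserve.

Run Divide on the unused part of $R\setminus R'$, and add the shares to the bundles.

Set $R=R'$.
}
Add $R$ to any one bundle, and \Return the allocation.
\caption{Main Protocol}
\label{alg:main}
\end{algorithm}

\subsection{Price the Cake}
\label{sub:price}

We first cut a piece into nearly linearly many parts that are small for everybody. This is impossible for arbitrary prescribed units, so we allow an agent's unit to be raised. In return, a raised agent receives a fractional share worth one unit to her and at most one unit to every other agent.

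\begin{lemma}\label{lem:market}
Let $0<\eta\le1$, let $Z$ be a piece partitioned into known pieces, and let $b_i>0$ satisfy $f_i(Z)\le2nb_i$. With $O(n\log(2n)/\eta)$ cuts, we can refine the partition into known pieces, called atoms, and find numbers $T_i\ge b_i$ and $x_{ia}\ge0$ with the following properties. Call agent $i$ raised if $T_i>b_i$.
\begin{enumerate}
\item[(a)] $f_i(a)\le\eta T_i$ for every atom $a$, and $f_i(Z)\le nT_i$.
\item[(b)] If $j$ is raised, then $\sum_ax_{ja}f_j(a)=T_j$ and $\sum_ax_{ja}f_i(a)\le T_i$ for all $i$. Otherwise all $x_{ja}$ are zero.
\item[(c)] $\sum_jx_{ja}\le2$ for every atom. If all agents are raised, then $\sum_jx_{ja}\ge1$ for every atom that somebody values positively.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(p)=p+\eta\ln(1+p/\eta)$. This function is increasing, $1\le\varphi'\le2$, and $\xi\mapsto\ln(1+e^\xi/\eta)$ is convex. For the current partition and $\beta\in\mathbb R^n$, define the \emph{price} of an atom and a convex objective by
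\[
p_a(\beta)=\max_i f_i(a)e^{-\beta_i},\qquad G(\beta)=\sum_a\varphi(p_a(\beta))+\sum_i\beta_i .
\]
The protocol minimizes $G$ subject to $\beta_i\ge\ln b_i$. If some atom has price above $\eta$ at the minimizer, an agent who attains that price halves the atom, and we repeat. Otherwise we stop and set $T_i=e^{\beta_i}$.

Fix a minimizer $\beta$ and write $p_a=p_a(\beta)$. The optimality conditions give weights $y_{ia}\ge0$, supported on the agents who attain $p_a$, such that $\sum_iy_{ia}=1$ whenever $p_a>0$, and
\[
w_i:=\sum_ay_{ia}\,p_a\varphi'(p_a)\le1,\qquad\text{with equality if }\beta_i>\ln b_i .
\]
Let $s_i=\sum_ay_{ia}p_a$, so that $w_i/2\le s_i\le w_i$. At termination, put $x_{ja}=y_{ja}/s_j$ for each raised agent $j$. Since $1/2\le s_j\le1$ and $f_i(a)\le p_aT_i$, properties (b) and (c) hold. So does (a), because $\sum_ap_a=\sum_is_i\le n$.

It remains to count the cuts. Let $\psi(\delta)=e^{-\delta}-1+\delta\ge0$. Convexity of the logarithmic term gives $\varphi(pe^{-\delta})\ge\varphi(p)-\delta p\varphi'(p)+p\psi(\delta)$. Averaging with the weights $y_{ia}$, we get for every feasible $\beta+\delta$
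\begin{equation}\label{eq:strong}
G(\beta+\delta)-G(\beta)\ge\sum_i\bigl(\delta_i(1-w_i)+s_i\psi(\delta_i)\bigr).
\end{equation}
Every term is nonnegative, as $\delta_i<0$ forces $w_i=1$. If $\delta_i\ge0$, then $\delta_i\ge\psi(\delta_i)$, so the $i$-th term is at least $\psi(\delta_i)/2$.

Suppose agent $j$ halves an atom of price above $\eta$, and let $G'$ be the new objective. Take any feasible $\beta'$, at which the halves have prices $p'$ and $p''$. The old atom has price at most $p'+p''$, so
\[
G'(\beta')-G(\beta')\ge\varphi(p')+\varphi(p'')-\varphi(p'+p'')=\eta\ln\Bigl(1+\frac{p'p''}{\eta(\eta+p'+p'')}\Bigr).
\]
The right side is nonnegative and nondecreasing in $p'$ and $p''$. If $\beta'_j\le\beta_j+\ln2$, then $p',p''\ge\eta/4$, and it is at least $\eta\ln(25/24)\ge\eta/25$. Otherwise \eqref{eq:strong} gives $G(\beta')\ge G(\beta)+\psi(\ln2)/2\ge G(\beta)+\eta/25$. Thus every cut increases the minimum by at least $\eta/25$.

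The minimum is always at least $\sum_i\ln b_i$. Taking $e^{\beta_i}=2nb_i$ makes the total price at most $n$, so the minimum never exceeds $\sum_i\ln b_i+n\ln(2n)+2n$. The bound on the number of cuts follows.
\end{proof}

\subsection{Mint Coins of Many Denominations}
\label{sub:mint}

We now build coin systems with geometrically shrinking units. It is essential that no agent's unit drops by more than a constant factor from one level to the next. This is what lets each level correct the errors of the level before.

\begin{lemma}\label{lem:mint}
Let $R$ be a known piece that every agent values positively, let $m,Q\ge1$ be integers, and let $0<\Gamma\le1/2$. With $O(nm^3Q\,\Gamma^{-2}\log(2n)\log(2nQ))$ cuts, we can find inside $R$ disjoint coin systems $(C^r_{j,h})$ for the levels $r=1,\dots,m$. Each has size $Q$ and accuracy $\Gamma$, and their units $t^r_i$ satisfy:
\begin{enumerate}
\item[(a)] $t_i^{r+1}\ge t_i^r/16$, and $t_i^{s}\le2n\,4^{r-s}t_i^r$ for $s\ge r$;
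\item[(b)] $t_i^1\ge f_i(R)/(16nQ)$, and $t_i^r\le4^{-r}f_i(R)/(2Q)$.
\end{enumerate}
Moreover,
\begin{enumerate}
\item[(c)] $f_i(R)/(32Q)\le f_i(\bigcup_jC^1_{j,h})\le f_i(R)/(4Q)$ for all $i$ and $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=\Gamma/m$ and $\eta=c\gamma^2/(Q\ln(2nQ))$, where $c$ is a small absolute constant. Round $r$ works inside a piece $Z^r$ with numbers $b^r_i$. We start with $Z^1=R$ and $b_i^1=f_i(R)/(2n)$. For $r\ge2$, the piece $Z^r$ is a disjoint union of known pieces $S^r_1,\dots,S^r_n$ such that
\begin{equation}\label{eq:seed}
f_i(S^r_i)\ge(1-(r-1)\gamma)b^r_i,\qquad f_i(S^r_j)\le(1+(r-1)\gamma)b^r_i .
\end{equation}
In both cases $f_i(Z^r)\le2nb_i^r$. Apply Lemma~\ref{lem:market} to $Z^r$, with the partition into the pieces $S^r_j$ when $r\ge2$, and call the resulting numbers $T^r_i$.

In round $1$ everybody is raised, because $T_i^1\ge f_i(R)/n$. In a later round, if $j$ is not raised, we reset $x_{ja}=1$ for the atoms inside $S^r_j$. Now, for all $i$ and $j$,
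\[
\sum_ax_{ia}f_i(a)\ge(1-(r-1)\gamma)T^r_i,\qquad
\sum_ax_{ja}f_i(a)\le(1+(r-1)\gamma)T^r_i,\qquad
\sum_jx_{ja}\le3 .
\]
We also have
\begin{equation}\label{eq:T}
f_i(Z^r)/n\le T_i^r\le2f_i(Z^r).
\end{equation}
The upper bound follows from $x_{ia}\le2$ if $i$ is raised, and from \eqref{eq:seed} otherwise.

Set $b_i^{r+1}=T_i^r/16$ and $t_i^r=T_i^r/(16Q)$. Send each atom $a$, independently of the others, to at most one destination: to $S_j^{r+1}$ with probability $x_{ja}/16$, and to $C^r_{j,h}$ with probability $x_{ja}/(16Q)$. These probabilities sum to at most $3/8$. We ask that, for all $i,j,h$:
\begin{itemize}
\item $f_i(C^r_{j,h})$ is within $\gamma t_i^r$ of its mean, and $f_i(S_j^{r+1})$ is within $\gamma b_i^{r+1}$ of its mean;
\item $f_i(Z^{r+1})\le f_i(Z^r)/4$, where the mean is at most $3f_i(Z^r)/16$;
\item if $r=1$, property (c) holds, where the mean lies between $f_i(R)/(16Q)$ and $f_i(R)/(8Q)$.
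\end{itemize}
Every atom is worth at most $\eta T_i^r\le2\eta f_i(Z^r)$ to agent $i$. By Fact~\ref{fact:tail}, each of these $O(n^2Q)$ requirements fails with probability at most $2\exp(-\Omega(\gamma^2/(Q\eta)))$. For small $c$, some outcome meets all of them, and we select it.

The coins then have accuracy $r\gamma\le\Gamma$, and \eqref{eq:seed} holds for $r+1$. They are disjoint from $Z^{r+1}$, and hence from all later coins. The first inequality in (a) is $T_i^{r+1}\ge b_i^{r+1}$. The rest of (a) and (b) follows from \eqref{eq:T} and $f_i(Z^{r+1})\le f_i(Z^r)/4$. The $m$ rounds use $O(mn\log(2n)/\eta)$ cuts.
\end{proof}

With $m=Q=1$ and $\Gamma=1/2$, property (c) provides the piece $R'$ in the Main Protocol. In all other uses, $m\ge\log_2(2n)$ and the parameters are
\begin{equation}\label{eq:par}
\Delta=100m,\qquad q_0=100m\Delta,\qquad P=4000m^2,\qquad\Gamma=\frac1{6P},\qquad Q=3mPq_0 .
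\end{equation}
One application of Lemma~\ref{lem:mint} then costs $O(nm^{14})$ cuts.

\subsection{Divide with High Precision}
\label{sub:divide}

Suppose a holding has small spread, and we try to remove the spread by reassigning and subsidizing items. The subsidies can be $n$ times larger than the spread. Paying them in rough coins would then create more error than it removes. The next lemma shows that this does not happen if a few items may be discarded.

\begin{lemma}\label{lem:prices}
Let every agent hold $q>2\Delta$ items. Let $w_i(Y)$ be real weights with $W_i=\max_Yw_i(Y)$, and suppose $w_i(Y)\ge W_i-H$ whenever $i$ holds $Y$. Let $\mathcal D$ be a set that contains at least $2\Delta$ items of every agent. Then we can give every agent exactly $q-\Delta$ items, discarding only members of $\mathcal D$, and find numbers $u_i$ and $\pi_Y$ such that
\[
w_i(Y)-\pi_Y\le u_i\quad\text{for all $i$ and all items $Y$, with equality if $i$ receives $Y$,}
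\]
and $|\pi_Y|\le H\bigl(1+(q/\Delta)\ln(2n)\bigr)$ for all $Y$.
\end{lemma}

\begin{proof}
Such reassignments exist, since each agent can discard $\Delta$ of her items in $\mathcal D$. Choose one of maximum total weight. This is a transportation problem, whose linear program has an integral optimum. Duality gives $u_i$ and $\pi_Y$ satisfying the displayed condition, with $\pi_Y\ge0$ on $\mathcal D$ and $\pi_Y=0$ for discarded items. We call $\pi_Y$ the price of $Y$.

Let $x>0$, and suppose that $N\ge1$ items have price at least $x$. None of them is discarded, so at least $\lceil N/(q-\Delta)\rceil$ agents receive one. Such an agent has $u_i\le W_i-x$. Each of her $q$ former items therefore has price at least $(W_i-H)-u_i\ge x-H$.

Suppose instead that $N\ge1$ items have price at most $-x$. None of them is in $\mathcal D$, so at least $\lceil N/(q-2\Delta)\rceil$ agents formerly held one. Such an agent has $u_i\ge W_i-H+x$. Each of her $q-\Delta$ new items therefore has price at most $-(x-H)$.

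In both cases, replacing $x$ by $x-H$ yields at least $\max\{q-\Delta,\,e^{\Delta/q}N\}$ items, because $\frac{q-\Delta}{q-2\Delta}\ge\frac q{q-\Delta}\ge e^{\Delta/q}$. If some price exceeds $\ell H$ in absolute value, for an integer $\ell\ge0$, then $\ell+1$ such steps yield at least $(q-\Delta)e^{\ell\Delta/q}$ items. There are only $nq\le2n(q-\Delta)$ items, so $\ell\le(q/\Delta)\ln(2n)$.
\end{proof}

The Sharpen Protocol (Algorithm~\ref{alg:sharpen}) applies this lemma once per level. It asks no queries.

\begin{algorithm}[ht]
\SetAlgoLined
\KwIn{A holding with $q_0$ items per agent, a starting level $r$, and unused coins.}
\KwOut{A holding with spread at most $2t_i^m$.}
\For{$s=r,\dots,m$}{
Choose a set $\mathcal D$ as in the proof of Lemma~\ref{lem:sharpen}.

Reassign the items by Lemma~\ref{lem:prices}, with $w_i(Y)=f_i(Y)/t_i^s$ and $H=32$.

Add to each remaining item $Y$ exactly $\lceil2P-\pi_Y\rceil$ level-$s$ coins of its new holder.
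}
\Return the holding.
\caption{Sharpen}
\label{alg:sharpen}
\end{algorithm}

\begin{lemma}\label{lem:sharpen}
Suppose that, in the input holding, each agent $i$ has spread at most $32t^r_i$ and values each of her own items at least at half her top value. Let $\tau_i^r=\sum_{s=r}^mt_i^s$. Then Algorithm~\ref{alg:sharpen} uses at most $3Pq_0$ coins per agent and level, and for every agent $i$:
\begin{enumerate}
\item[(a)] she ends with at least $q_0/2$ items and with spread at most $2t_i^m$;
\item[(b)] her top value grows by at least $P\tau_i^r/2$ and at most $4P\tau_i^r$;
\item[(c)] the final items contain at least half of her value of the union of the input items.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $q$ of items per agent stays between $99m\Delta$ and $q_0$. Let $F_i$ be agent $i$'s value of the union of the input items. Each input item is worth at most $2F_i/q_0$ to her.

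At each step we choose $\mathcal D$ so that it contains at least $2\Delta$ items of every agent, and so that the input parts of its items are together worth at most $F_i/(2m)$ to every agent $i$. To see that such a set exists, include each item independently with probability $4\Delta/q\le1/(4m)$. By Fact~\ref{fact:tail}, each of the $2n$ requirements fails with probability at most $2e^{-\Delta/3}<1/(2n)$. Summing over the steps gives (c).

Assume that the spreads are at most $32t_i^s$ before step $s$. Lemma~\ref{lem:prices} gives $|\pi_Y|\le32(1+100m^2)\le P$. Hence each item receives between $P$ and $3P$ coins, and $|u_i-W_i|\le P$. Measure agent $i$'s values in units of $t_i^s$, and note that $3P\Gamma=1/2$. After the step, each of her own items is worth at least $u_i+2P-1/2$, and every remaining item is worth at most $u_i+2P+3/2$. So her spread is at most $2t_i^s$, which is at most $32t_i^{s+1}$ if $s<m$. Her top value has grown by between $(P-1/2)t_i^s$ and $(3P+3/2)t_i^s$. Induction gives (a) and (b).
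\end{proof}

Repeating this on successive residues gives the Divide Protocol.

\begin{theorem}[Divide]\label{thm:divide}
Let $R$ be a known piece and let $m\ge\max\{2,\log_2(2n)\}$. With $O(nm^{18})$ cuts, we can find a complete allocation of $R$ in which each agent $i$ has envy at most $65\cdot4^{-m}f_i(R)$.
\end{theorem}

\begin{proof}
We work in passes. Let $\widehat R$ be the residue before a pass. Agents who value it at zero sit out and gain no envy; if all do, we hand out $\widehat R$ arbitrarily and stop. For the others, apply Lemma~\ref{lem:mint} to $\widehat R$. Let agent $j$ hold the coins $C^1_{j,1},\dots,C^1_{j,q_0}$. The spreads are at most $2\Gamma t_i^1\le32t_i^2$, so we may run Sharpen from level $2$. Give each agent the union of her final items, and return everything else to the residue.

Let $\theta=q_0/Q=\Theta(m^{-3})$. The pass creates envy at most $2q_0t_i^m\le\theta4^{-m}f_i(\widehat R)$. By Lemmas~\ref{lem:mint}(c) and~\ref{lem:sharpen}(c), it allocates at least a $\theta/64$ fraction of every agent's value of $\widehat R$. The values of the successive residues thus sum to at most $64f_i(R)/\theta$, and the total envy is at most $64\cdot4^{-m}f_i(R)$. After $O(m/\theta)=O(m^4)$ passes, the residue is worth at most $4^{-m}f_i(R)$ to every agent $i$, and we give it to anyone.
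\end{proof}

\subsection{Repair an Allocation}
\label{sub:repair}

Divide alone has a cost that is polynomial in $\log(1/\varepsilon)$. To make the dependence linear, we fix $m$ in terms of $n$ and improve an existing allocation round by round. No bundle may be discarded now, so Lemma~\ref{lem:prices} is unavailable and large subsidies must be paid precisely.

Let $n\ge2$, let $p^*=\lceil\log_2n\rceil$, let $g$ be the least integer with $4^g\ge10^4nm^2$, and let $r_0=2g(p^*+1)$. From now on, $m$ is the least positive integer with
\begin{equation}\label{eq:m}
m>4(r_0+g).
\end{equation}
Since $g=O(\log(nm))$, we have $m=O(\log^2n)$. Also $m\ge\max\{12,p^*+1\}$.

Let $R$ be a known piece that everybody values positively, and apply Lemma~\ref{lem:mint} to it. For each $r=1,\dots,m$, run Sharpen from level $r$ on a holding of empty items. The choice of $Q$ lets these $m$ runs use disjoint coins. Call the resulting items \emph{tokens of rank $r$}, and let $z_i^r$ be agent $i$'s top value among them. She holds at least $q_0/2$ such tokens, each worth at least $z_i^r-2t_i^m$ to her.

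By Lemma~\ref{lem:sharpen}(b), $P\tau_i^r/2\le z_i^r\le4P\tau_i^r$. By Lemma~\ref{lem:mint}(a), $\tau_i^r\le17\tau_i^{r+1}$ and $\tau_i^s\le2n4^{r-s}\tau_i^r$ for $s\ge r$. With $\Lambda=136$, it follows that
\begin{equation}\label{eq:z}
z_i^r\le\Lambda z_i^{r+1},\qquad z_i^m\le8z_i^r,\qquad z_i^s\le\frac{z_i^r}{625m^2}\quad\text{for }s\ge r+g .
\end{equation}

The ratios $z_i^r/z_i^{r+1}$ depend on the agent, so tokens do not form a common currency. We get around this by offering a menu of payments and letting the recipient choose.

\begin{definition}[Ladder]
A purse is a vector $\sigma\in\mathbb Z_{\ge0}^m$, which agent $i$ values at $z_i(\sigma)=\sum_r\sigma_rz_i^r$. A menu is a finite nonempty set of purses. A ladder is a sequence of menus $\mathcal M_0=\{0\},\mathcal M_1,\dots,\mathcal M_N$ whose values $U_i(l)=\max_{\sigma\in\mathcal M_l}z_i(\sigma)$ satisfy
\[
0\le U_i(l+1)-U_i(l)\le2z_i^m\qquad\text{for all }i\text{ and }l<N .
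\]
It has $E$ floors if there are indices $0=l_0<l_1<\dots<l_E\le N$ with $U_i(l_{e+1})\ge U_i(l_e)+z_i^{r_0}$ for all $i$ and $e<E$.
\end{definition}

A ladder rises in steps that are tiny for everybody, and from one floor to the next everybody gains substantially. The point of the next lemma is that $n$ floors need only a few tokens of each rank.

\begin{lemma}\label{lem:ladder}
There is a ladder with $n$ floors in which every entry of every purse is at most $\Lambda m$.
\end{lemma}

\begin{proof}
We first describe how to \emph{climb to rank $r$}, where $g<r\le m$, from a ladder whose last values satisfy $U_i<z_i^r$ for all $i$. As long as some agent has $U_i<z_i^r$, build a purse greedily. Go through the ranks $1,\dots,m$ in order, and add as many tokens of each rank as possible subject to $z_j(\sigma)\le U_j+2z_j^m$ for all $j$. Append a new menu, consisting of the last menu together with this purse, and update the values $U_j$.

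The agent with $U_i<z_i^r$ has a cap below $17z_i^r$. By \eqref{eq:z}, no token of rank at most $r-g$ fits. After rank $s$ is finished, some agent $j$ has less than $z_j^s$ room left, so at most $\Lambda$ tokens of rank $s+1$ are added. After rank $m$, some agent $j$ values the purse above $U_j+z_j^m$, so the purse has not been used before in this climb. There are finitely many purses with entries at most $\Lambda$, so the climb ends, with $U_i\ge z_i^r$ for all $i$. At that point the purses from before the climb are nobody's best choice, and we delete them from the last menu. That menu now has entries at most $\Lambda$ and uses only ranks above $r-g$.

Let $r_p=r_0-2gp$, so that $r_p\ge2g$ for $p\le p^*$. We construct by induction a ladder $L_p$ with $2^p$ floors whose purses have entries at most $(p+1)\Lambda$ and use only ranks above $r_p-g$. The ladder $L_0$ is obtained by climbing from $\{0\}$ to rank $r_0$.

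Let $p<p^*$. The purses of $L_p$ contain at most $\Lambda m^2$ tokens, all of rank above $r_{p+1}+g$. By \eqref{eq:z}, each is worth less than $z_i^{r_{p+1}}$ to each agent $i$. So we may extend $L_p$ by climbing to rank $r_{p+1}$. Let $\mathcal M$ be the last menu of this climb. For each menu $\mathcal M_l$ of $L_p$ in turn, append
\[
\mathcal M+\mathcal M_l=\{\sigma+\sigma':\sigma\in\mathcal M,\ \sigma'\in\mathcal M_l\}.
\]
An agent's value of this menu is the sum of her values of $\mathcal M$ and $\mathcal M_l$. The appended part therefore repeats the increments of $L_p$ and adds $2^p$ floors, while its entries are at most $(p+2)\Lambda$. This defines $L_{p+1}$, and $L_{p^*}$ proves the lemma.
\end{proof}

\begin{theorem}[Repair]\label{thm:repair}
Let $A_1,\dots,A_n$ be known bundles disjoint from $R$, in which each agent $i$ has envy at most $2^{1-m}f_i(R)$. With $O(nm^{14})$ cuts, we can permute the bundles and add disjoint parts of $R$ to them so that each agent $i$ has envy at most $4^{-m}f_i(R)$.
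\end{theorem}

\begin{proof}
Build the tokens and the ladder above, and write $w_{ij}=f_i(A_j)$. By Lemma~\ref{lem:mint}, \eqref{eq:par} and \eqref{eq:m},
\[
\frac{z_i^{r_0}}4\ge\frac{P\,t_i^{r_0}}8\ge\frac{16^{-r_0}f_i(R)}{24\cdot10^4nm^3}\ge16^{-r_0-g}f_i(R)\ge2^{1-m}f_i(R).
\]
Hence $w_{ij}\le w_{ii}+z_i^{r_0}/4$ for all $i,j$. Also $2z_i^m\le z_i^{r_0}/4$ by \eqref{eq:z}.

We now run an auction, which needs no queries. Agent $i$ has a threshold $a_i$, initially $\max_jw_{ij}$, and at first no bundle is matched. While some bundle $j$ is unmatched, let $l$ be the least index such that $w_{ij}+U_i(l)>a_i$ for some agent $i$. Match $j$ to this agent, set its \emph{height} $h_j=l$, and set $a_i=w_{ij}+U_i(l)$. Her previous bundle, if any, becomes unmatched. We have $l\ge1$, and thresholds never decrease. So the minimality of $l$ keeps the invariant
\begin{equation}\label{eq:auction}
w_{ij}+U_i(h_j)\le a_i+2z_i^m\qquad\text{for every agent $i$ and every matched bundle $j$.}
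\end{equation}

We claim that the index $l$ always exists. If not, the unmatched bundle $j$ also satisfies \eqref{eq:auction} when we set $h_j=N$. Let $\lambda_i$ be the height of the bundle matched to agent $i$, or $0$ if she has none. Then $a_i\le w_{ii}+z_i^{r_0}/4+U_i(\lambda_i)$. If bundle $i$ is matched or equals $j$, then \eqref{eq:auction} for agent $i$ and bundle $i$ gives
\[
U_i(h_i)<U_i(\lambda_i)+z_i^{r_0}.
\]
In terms of the floor indices, this says that $\lambda_i\le l_e$ implies $h_i<l_{e+1}$, for $e<n$.

Let $j_1=j$, and let $j_{e+1}$ be the bundle matched to agent $j_e$. These indices are distinct, because $j_1$ is unmatched. So the sequence stops after $E\le n$ terms at an agent $j_E$ who has no bundle. Going backwards from $\lambda_{j_E}=0$, we get $h_{j_E}<l_1$, then $h_{j_{E-1}}<l_2$, and finally $h_{j_1}<l_E\le N$. This contradiction proves the claim.

Every step raises a threshold within a finite set of values, so the auction ends with a perfect matching. An agent matched to bundle $j$ receives $A_j$ and her favorite purse in $\mathcal M_{h_j}$, paid in her own tokens. She has enough of them, since $\Lambda m\le q_0/2$. Her share is worth at least $a_i-2\Lambda m^2t_i^m$ to her. No token of rank $r$ is worth more than $z_i^r$ to her, so by \eqref{eq:auction} every other share is worth at most $a_i+2z_i^m$. Her envy is at most $(2\Lambda m^2+8P)t_i^m\le9Pt_i^m\le4^{-m}f_i(R)$, by Lemma~\ref{lem:mint}(b).
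\end{proof}

\subsection{Analysis of Main Protocol}

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0<\varepsilon\le1/2$, and let $R$ be a known piece, for example the whole cake. A deterministic protocol finds a complete allocation of $R$ in which every agent $i$ has envy at most $\varepsilon f_i(R)$. It uses $O(n\log^{36}n\cdot\log(1/\varepsilon))$ cuts and $O(n^2\log^{36}n\cdot\log(1/\varepsilon))$ queries.
\end{theorem}

\begin{proof}
Agents who value $R$ at zero can be left out, and the case of at most one remaining agent is trivial. Otherwise run Algorithm~\ref{alg:main}, with $m$ as in \eqref{eq:m}.

We claim that before each round, agent $i$ has envy at most $2^{-m}f_i(R)$, where $R$ is the current residue. This holds at the start. Since $f_i(R\setminus R')\ge3f_i(R)/4$, Theorem~\ref{thm:repair} applies to the reserve $R\setminus R'$. After Repair and Divide, the envy is at most
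\[
(1+65)\,4^{-m}f_i(R)\le66\cdot32\cdot4^{-m}f_i(R')\le2^{-m}f_i(R'),
\]
as $m\ge12$. This proves the claim.

Each round divides the value of the residue by at least $4$. The final residue is thus worth at most $\varepsilon/2$ times the input piece to every agent. After it is handed out, the envy is at most twice this amount. A round makes $O(nm^{18})=O(n\log^{36}n)$ cuts, and each cut costs $n+1$ queries.
\end{proof}

\section{Exact Envy-Freeness for Piecewise Polynomial Densities}
\label{sec:exact}

Fix a constant $d$. Suppose that each agent has a density that is a polynomial of degree at most $d$ on each of at most $k$ intervals. The breakpoints and the number $k$ are unknown. Since Theorem~\ref{thm:main} makes precision cheap, we can afford a reserve so small that it probably misses every breakpoint. On such a reserve the densities can be learned, and the following lemma removes the last envy with few cuts.

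\begin{lemma}\label{lem:finish}
Let $R$ be a union of at most $2n$ intervals, on each of which every agent's density is a given polynomial of degree at most $d$. Suppose $f_i(R)\ge\delta>0$ for all $i$, and let $\kappa=2n^2(nd+1)$. Let $A_1,\dots,A_n$ be known bundles, disjoint from $R$, with envy at most $\delta/(n^2\kappa)$. Then, without queries, we can permute the bundles and distribute all of $R$ among them, using $O(n)$ new endpoints, so that the result is envy-free.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the density of agent $i$. Choose $T\in\mathbb R^n_{>0}$ to minimize
\[
\int_R\max_i\frac{\rho_i(x)}{T_i}\,dx+\sum_i\ln T_i .
\]
A minimizer exists, because this is at least $\sum_i(f_i(R)/(nT_i)+\ln T_i)$. Scaling $T$ shows that the integral equals $n$ at the minimizer. Hence $T_i\ge f_i(R)/n\ge\delta/n$.

For $h\ge0$, let $E_i(h)$ be the set of $x\in R$ with $(1+h)\rho_i(x)/T_i\ge\max_j\rho_j(x)/T_j$. Replacing $T_i$ by $T_i/(1+h)$ increases the integral by at most $hf_i(E_i(h))/T_i$ and decreases the sum by $\ln(1+h)$. Letting $h$ decrease to $0$ gives $f_i(E_i(0))\ge T_i$.

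On each interval of $R$, the set $E_i(0)$ is defined by fewer than $n$ polynomial inequalities of degree at most $d$. Up to finitely many points, it therefore consists of at most $2n(nd+1)$ intervals in all. Choose the most valuable one for each agent, and apply Fact~\ref{fact:connected} to the densities restricted to these intervals. Each agent gets at least $1/n$ of her chosen interval. This yields disjoint intervals $J_i\subseteq E_i(0)$ with $f_i(J_i)\ge T_i/\kappa$. A part of $J_i$ worth $sT_i$ to agent $i$ is worth at most $sT_j$ to every agent $j$.

Let $w_{ij}=f_i(A_j)/T_i$ and $e=1/(n\kappa)$, so that $w_{ij}\le w_{ii}+e$. Choose an assignment of bundles that maximizes the total weight. By duality, there are subsidies $s_j$ with $\min_js_j=0$ such that every agent $i$ receives a bundle maximizing $w_{ij}+s_j$.

Suppose two consecutive values among the subsidies differ by more than $e$, and let $S$ be the set of bundles above this gap. The original owner of a bundle in $S$ strictly prefers it to every bundle outside $S$. So these owners receive exactly the bundles in $S$. Lowering all subsidies in $S$ until the gap equals $e$ creates no envy. We may thus assume that $0\le s_j\le(n-1)e\le1/\kappa$.

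If agent $i$ receives $A_j$, add a subinterval of $J_i$ worth exactly $s_jT_i$ to her. The result is envy-free. Finally, concatenate the rest of $R$, divide it by Fact~\ref{fact:connected}, and add these envy-free shares.
\end{proof}

\begin{algorithm}[ht]
\SetAlgoLined
\KwIn{The cake $[0,1]$ and the degree bound $d$.}
\KwOut{A complete envy-free allocation.}
\For{$\delta=(2n)^{-2},(2n)^{-4},(2n)^{-8},\dots$}{
For each agent $i$, draw $\xi_i$ uniformly from $[0,1-\delta]$, and ask her for an interval $I_i=[x_i,y_i]$ with $f_i([0,x_i])=\xi_i$ and $f_i(I_i)=\delta$.

Record the endpoints, which split $R=\bigcup_iI_i$ into at most $2n$ cells.

Record $d$ interior points of each cell, and fit to each agent and cell the polynomial density of degree at most $d$ that matches these records.

If a fitted density takes a negative value on its cell, go to the next iteration.

Allocate $[0,1]\setminus R$ by Theorem~\ref{thm:main}, with $\varepsilon=\delta/(n^2\kappa)$.

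Apply Lemma~\ref{lem:finish} to the fitted densities, and record the new endpoints.

If the recorded values show that the allocation is envy-free, \Return it.
}
\caption{Exact Protocol}
\label{alg:exact}
\end{algorithm}

\begin{theorem}\label{thm:exact}
Every allocation returned by Algorithm~\ref{alg:exact} is complete and envy-free, whatever the valuations. If every density is piecewise polynomial of degree at most $d$ with at most $k$ pieces, then the algorithm stops with probability one and uses $O(n^2\log^{36}n\cdot\log(nk))$ queries in expectation.
\end{theorem}

\begin{proof}
The last test uses true values, so the output is always correct. An iteration costs $O(n^2\log^{36}n\cdot\log(1/\delta))$ queries. This is the cost of Theorem~\ref{thm:main}, and all other steps need $O(n^2)$ queries.

A fixed point $x$ can lie in the interior of $I_i$ only if $\xi_i\le f_i([0,x])\le\xi_i+\delta$, which has probability at most $2\delta$. There are fewer than $nk$ breakpoints. With probability at least $1-2n^2k\delta$, none of them lies in the interior of any $I_i$. In that case each cumulative value function is a polynomial of degree at most $d+1$ on each cell, and the $d+2$ recorded points determine it. The fitted densities are then the true ones, and the iteration succeeds by Lemma~\ref{lem:finish}.

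Once $\delta\le1/(8n^2k)$, each iteration fails with probability at most $1/4$, while the cost bound only doubles from one iteration to the next. The first such $\delta$ has $\log(1/\delta)=O(\log(nk))$. Summing the two geometric series proves the bound.
\end{proof}

\section{A Matching Lower Bound}
\label{sec:lower}

For $\varepsilon=0$, the following bound is due to Procaccia~\cite{Pro} for deterministic protocols and to Farhadi and Hajiaghayi~\cite{FH} for randomized ones. We extend it to all small $\varepsilon$.

\begin{theorem}\label{thm:lower}
Let $n\ge6$ and $0\le\varepsilon\le1/10$. Suppose a protocol returns a complete $\varepsilon$-envy-free allocation with probability at least $2/3$ on every profile of positive step densities with at most five pieces each. Then it makes $\Omega(n\min\{n,1/\varepsilon\})$ queries in expectation when all agents have the uniform density.
\end{theorem}

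\begin{proof}
Let $X$ be the expected number of queries on the uniform profile. In a successful run on that profile, every bundle has length at most $1/n+\varepsilon$.

Split the cake into $B=\lfloor(3/n+5\varepsilon)^{-1}\rfloor\ge1$ equal blocks, and split each block into $L$ equal cells. Outputs are finite, so we can choose $L$ such that, with probability at most $1/100$, the run succeeds and its output has more than $BL/100$ endpoints.

Independently of the run, pick an agent $i$ and a cell uniformly at random. Halve her density on the block containing the cell, and spread the removed value $1/(2B)$ evenly over the cell. The run on this profile is the same as on the uniform one, unless a query to $i$ has an endpoint or an answer in the interior of the block. That has probability at most $2X/(nB)$. Therefore, with probability at least
\[
\frac23-\frac{2X}{nB}-\frac2{100}-\frac1n ,
\]
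the two runs coincide, the uniform run succeeds, and the whole cell goes to one agent other than $i$. Agent $i$ then has envy at least $1/(2B)-1/n-\varepsilon>\varepsilon$. The displayed probability must thus be at most $1/3$, which gives $X\ge nB/14$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Nearly quadratically many queries suffice for envy-freeness up to any quasipolynomially small error, and for exact envy-freeness when the densities have quasipolynomially many polynomial pieces. Several questions remain. The first is whether a randomized protocol can find an exactly envy-free allocation with $n^{2+o(1)}$ queries for arbitrary valuations. By Theorem~\ref{thm:exact}, a lower bound of $n^{2+c}$ against such protocols cannot come from step densities with fewer than $2^{n^{c-o(1)}}$ pieces. Next, our protocols use unrestricted computation and lose many logarithmic factors, and a practical version would be valuable. Finally, on sparse graphs each agent has only a few comparisons to make. Can local envy-freeness then be achieved with a number of queries nearly linear in the number of edges?

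\end{document}
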